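\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\trans}{^\top}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mdso}{\ddot{\mathcal{S}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\len}{\operatorname{len}}
\newcommand{\wid}{\operatorname{wid}}

\title{Inverse eigenvalue problem for planar graphs, membranes, and the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the finite sequences that occur as the first eigenvalues of a Schr\"odinger operator on the two-sphere and, up to an additive constant, of the Neumann or Dirichlet Laplacian on a plane domain. The only conditions are $\lambda_1<\lambda_2<\lambda_5$ and $\lambda_k<\lambda_{2k}$ for $k\geq 3$. Their necessity is known. We prove their sufficiency by constructing stable discrete Schr\"odinger operators on planar graphs and passing to the continuum through congruent quotient matrices.
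\end{abstract}

\medskip

\noindent{\bf AMS subject classifications:}
05C50, 15A29, 35P05, 58J50.

\section{Introduction}

Let $H$ be a symmetric matrix, or a self-adjoint operator that is bounded below and has discrete spectrum, with eigenvalues $\lambda_1\leq\lambda_2\leq\cdots$. Write $n_-(H-\lambda I)$ for the number of eigenvalues below $\lambda$ and $n_0(H-\lambda I)$ for the multiplicity of $\lambda$. When $H$ lives in the plane, which values can these numbers take, for all $\lambda$ together? Equivalently, with which finite sequences can the spectrum begin? Nodal domain theorems are the classical source of restrictions. In this paper, we show that the known restrictions are the only ones.

For a simple graph $G$, let $\mdso(G)$ be the set of real symmetric matrices indexed by $V(G)$ whose off-diagonal entries are negative on the edges and zero elsewhere. These are the \emph{discrete Schr\"odinger operators} of $G$. The discrete nodal domain theorem \cite{DGLS01} bounds the number of nodal domains of an eigenvector in terms of $n_-$ and $n_0$, and Lin \cite{Lin26} recently derived this and related bounds from congruent quotient matrices $S\trans(A-\lambda I)S$. On a planar graph, nodal domains also limit the multiplicity of the second eigenvalue to three, provided that the multiplicity is stable under perturbation \cite{CdV90,vdH95}.

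The continuous theory is older. From Courant's nodal domain theorem, Cheng \cite{Cheng76}, Besson \cite{Besson80}, and Nadirashvili \cite{Nad87} obtained bounds on the multiplicity of $\lambda_k$, leading to $2k-1$ for the sphere and for plane domains. For $k\geq3$ this was lowered to $2k-3$ on the sphere and on simply connected domains \cite{HHN99,HMN99,BH26}, and the shortage of examples with high multiplicity was pointed out in \cite{HMN99}. Very recently, Chen, Long, and Zhang \cite{CLZ26} proved the bound $k$ for $k\geq 3$ and showed that it is sharp. Altogether, these spectra satisfy
\begin{equation}
\label{eq:adm}
    \lambda_1<\lambda_2<\lambda_5
    \quad\text{and}\quad
    \lambda_k<\lambda_{2k}\ \text{ for all } k\geq 3.
\end{equation}

In the inverse direction, Colin de Verdi\`ere \cite{CdV87} showed in 1987 that every finite sequence $0=\lambda_1<\lambda_2\leq\cdots\leq\lambda_N$ begins the Laplace spectrum of some metric on any closed connected manifold of dimension at least three. On an arbitrary closed surface, and for the Neumann problem on plane domains, he realized the strictly increasing sequences. For sequences with repetitions, the problem has to our knowledge remained open in the plane and on the sphere. Sharpness of a multiplicity bound concerns one eigenvalue, and it does not tell whether several multiple eigenvalues can coexist, or where they can be.

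We prove that every finite nondecreasing sequence satisfying \eqref{eq:adm} begins the spectrum of
\begin{itemize}
\item a discrete Schr\"odinger operator of a connected planar graph, in a stable way;
\item a Schr\"odinger operator with a smooth potential on the round sphere;
\item the Neumann Laplacian of a smooth plane domain, when $\lambda_1=0$; and
\item the Dirichlet Laplacian of a smooth plane domain, after a large constant is added to every term.
\end{itemize}
Thus \eqref{eq:adm} is a complete answer in each case (Theorem~\ref{thm:main}). Our contribution is the sufficiency. The necessity is quoted from \cite{Nad87,CLZ26}, and no construction below depends on it.

The idea is to represent each eigenvalue by one vertex and to couple these vertices by long, weakly conducting paths. As in the theory of tunneling between wells \cite{HS84}, two vertices with the same eigenvalue interact mainly along shortest routes. A route changes sign when it passes through the vertex of a smaller eigenvalue, so two routes can cancel. We cancel all interactions among $m$ vertices in the plane with the help of only $m-1$ smaller eigenvalues, and this count is the inequality $\lambda_k<\lambda_{2k}$. Different eigenvalues are kept from interfering by giving each its own type of path, which conducts best at that eigenvalue.

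Section~\ref{sec:tools} collects the tools and defines stability. Section~\ref{sec:network} draws the routes, and Section~\ref{sec:discrete} turns them into a discrete Schr\"odinger operator. The passage to the continuum and the main theorem are in Section~\ref{sec:continuum}. Some questions are left for Section~\ref{sec:conclusion}.

We close with the notation. A \emph{domain} is a bounded connected open subset of $\R^2$ with $C^\infty$ boundary, possibly with holes. Throughout, $\Lambda=(\lambda_1,\ldots,\lambda_N)$ is a nondecreasing sequence, and it is \emph{admissible} if it satisfies those inequalities in \eqref{eq:adm} whose indices are at most $N$. Its distinct values are $\theta_1<\cdots<\theta_r$. The $j$-th \emph{block} is $C_j=\{i:\lambda_i=\theta_j\}$, and we put $k_j=\min C_j$ and $m_j=|C_j|$. Then $\Lambda$ is admissible if and only if
\[
    m_1=1,\qquad m_2\leq 3,\qquad m_j\leq k_j\ \text{ for } j\geq 3.
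\]
The principal submatrix of $A$ on a set $U$ is $A[U]$.

\section{Quotient matrix and stability}
\label{sec:tools}

For a quadratic form $q$, let $n_-(q)$ be the largest dimension of a subspace on which $q$ is negative definite, and let $n_0(q)$ be the dimension of the kernel of its bilinear form. In general, a congruent quotient matrix only gives inequalities for these numbers \cite{Lin26}. We need the standard situation in which it gives equalities.

\begin{lemma}
\label{lem:quotient}
Let $q$ be a bounded quadratic form on a real Hilbert space $\mathcal{H}$, and let $\ell:\mathcal{H}\to\R^V$ be a bounded surjective linear map, with $V$ finite. Suppose $q(u)\geq c\|u\|^2$ on $\ker\ell$ for some $c>0$. Then there is a symmetric matrix $q/\ell$ with
\[
    x\trans(q/\ell)x=\min\{q(u):\ell u=x\},
\]
and $n_-(q/\ell)=n_-(q)$ and $n_0(q/\ell)=n_0(q)$. The hypotheses are open, and $q/\ell$ is continuous, with respect to the norm topology on $(q,\ell)$.
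\end{lemma}
\begin{proof}
By the Lax--Milgram theorem, for each $x$ there is a unique $Sx$ with $\ell Sx=x$ that is $q$-orthogonal to $\ker\ell$. The map $S$ is linear, and $q(Sx+w)=q(Sx)+q(w)$ for $w\in\ker\ell$. Hence $q$ is the orthogonal sum of the form $x\mapsto q(Sx)$ and a positive definite form, which gives the first two claims. If $Q$ is the operator of $q$, then $Sx$ is obtained by inverting $(u,z)\mapsto(Qu-\ell^*z,\ell u)$. This operator is invertible and depends continuously on $(q,\ell)$, and the last claim follows.
\end{proof}

For matrices we also use Schur complements: if $B[U]$ is invertible, then the inertia of $B$ is the sum of the inertias of $B[U]$ and of its Schur complement. Exact multiplicities will come from the following form of Brouwer's theorem.

\begin{lemma}[Poincar\'e--Miranda; see, e.g., \cite{Kulpa97}]
\label{lem:miranda}
Let $F:[-1,1]^p\to\R^p$ be continuous. If for each $i$ we have $F_i<0$ on the face $s_i=-1$ and $F_i>0$ on the face $s_i=1$, then $F$ has a zero.
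\end{lemma}

The next definition adapts Colin de Verdi\`ere's weak Arnold hypothesis \cite{CdV88} to several eigenvalues.

\begin{definition}
\label{def:stable}
Let $A(s)\in\mdso(G)$ depend smoothly on $s$ in a cube $\cQ$. This family \emph{stably realizes} $\Lambda$ if there is $\eps_0>0$ with the following property. Whenever $B_1(s),\ldots,B_r(s)$ are symmetric matrices, continuous in $s$, such that
\[
    \|B_j(s)-(A(s)-\theta_jI)\|\leq\eps_0 \quad\text{for all $j$ and $s$},
\]
there is one $s\in\cQ$ at which $n_-(B_j(s))=k_j-1$ and $n_0(B_j(s))=m_j$ for all $j$.
\end{definition}

Taking $B_j(s)=A(s)-\theta_jI$ shows that the spectrum of some $A(s)$ begins with $\Lambda$.

\begin{example}
The Laplacian matrix of the star $K_{1,5}$ has eigenvalues $0,1,1,1,1,6$, which violate \eqref{eq:adm}. So planarity alone does not force \eqref{eq:adm}. Theorem~\ref{thm:main} shows that $(0,1,1,1,1)$ is not stably realized on any connected planar graph.
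\end{example}

Finally, we state the known restrictions.

\begin{theorem}[Nadirashvili \cite{Nad87}; Chen, Long, and Zhang \cite{CLZ26}]
\label{thm:upper}
Let $H$ be a Schr\"odinger operator with smooth metric and smooth real potential on $S^2$, or the Dirichlet or Neumann Laplacian of a domain. Then $\lambda_1$ is simple, $\lambda_2$ has multiplicity at most $3$, and $\lambda_k$ has multiplicity at most $k$ for $k\geq3$.
\end{theorem}

\section{Planar network}
\label{sec:network}

In this section, we construct the routes along which the interactions will cancel.

\begin{definition}
A \emph{network} for $\Lambda$ is a connected plane multigraph $\Gamma$ with $N$ distinguished vertices $1,\ldots,N$, called \emph{terminals}, in which each edge $e$ has a \emph{type} in $\{1,\ldots,r\}$ and a \emph{length} $\len(e)>0$. Given $\eta>0$, the \emph{$j$-cost} of $e$ is $\len(e)$ if $e$ has type $j$, and $(1+\eta)\len(e)$ otherwise. A \emph{route} between $a,b\in C_j$ is a walk from $a$ to $b$ with no interior vertex in $C_j$. Its cost is the sum of the $j$-costs of its edges.
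\end{definition}

\begin{lemma}
\label{lem:network}
Let $\Lambda$ be admissible and $0<\eta\leq1$. There is a network such that the following hold for every $j$ and every two distinct $a,b\in C_j$.
\begin{enumerate}[label={\rm(\arabic*)}]
\item Exactly two routes $P^+_{ab}$ and $P^-_{ab}$ between $a$ and $b$ have minimum cost, and all their edges have type $j$.
\item No interior vertex of $P^+_{ab}$ is a terminal. Exactly one interior vertex of $P^-_{ab}$ is a terminal, and it belongs to $C_1\cup\cdots\cup C_{j-1}$.
\item Some edge $e_{ab}$ of $P^+_{ab}$ lies on no other route $P^\pm_{a'b'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call $C_2$ \emph{exceptional} if $m_2=3$. All other blocks are \emph{regular} and satisfy $m_j\leq k_j$.

\emph{Terminals.} We place the terminals at distinct points of the $x$-axis and identify them with their coordinates. Put the first terminal at $0$. If $C_2$ is exceptional, put its terminals at $-1$, $d$, and $1$, where $d=\eta/8$. Then treat the remaining blocks in increasing order. When $C_j$ is reached, the $k_j-1$ earlier terminals cut the axis into $k_j\geq m_j$ intervals, and we put the terminals of $C_j$ in distinct intervals. Thus, for a regular block $C_j=\{b_1<\cdots<b_m\}$, we may choose terminals $v_2,\ldots,v_m$ of earlier blocks with
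\[
    b_1<v_2<b_2<\cdots<v_m<b_m.
\]

\emph{Arcs.} Join consecutive terminals along the axis by segments of type $1$. For $a<b$, let $f_{ab}(x)=(x-a)(b-x)$ on $[a,b]$.

Let $C_j$ be regular with $m\geq2$, and put $\psi(x)=\prod_{q}(x-b_q)^2$. For each of the pairs
\[
    (a,b)=(b_p,v_q)\quad(1\leq p<q\leq m),\qquad
    (a,b)=(v_q,b_q)\quad(2\leq q\leq m),
\]
draw two arcs of type $j$: the \emph{lower} arc $y=-jf_{ab}(x)$ and the \emph{upper} arc $y=j(f_{ab}(x)+\psi(x))$. See Figure~\ref{fig:network}. The homeomorphism $(x,y)\mapsto(x,j\psi(x)-y)$ maps the lower half of this drawing onto the upper half. The two halves meet only in $C_j$, and the upper half contains no other terminal.

If $C_2$ is exceptional, draw six arcs of type $2$: the arcs $y=-Kf_{ab}(x)$ for $(a,b)=(-1,0),(0,1)$, and the arcs $y=Kf_{ab}(x)$ for $(a,b)=(0,d),(d,1),(-1,d),(-1,1)$. They form a plane drawing of $K_4$. Let $\rho\leq d$ be the smallest positive coordinate of a terminal, and let $\xi=\eta\rho/4$. Choose $K>r$ so large that each of the six arcs meets arcs of other types only within horizontal distance $\xi$ of its ends.

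Apart from the segments on the axis, distinct arcs are graphs of distinct polynomials, so there are finitely many intersection points. Let the vertices of $\Gamma$ be the terminals, the ends of the arcs, and the intersection points, and let the edges be the resulting pieces of arcs. Then $\Gamma$ is connected, and its vertices on the axis are exactly the terminals. Each edge $e$ lies over an interval of positive width $\wid(e)$. Each of the six exceptional arcs has one \emph{main edge}, whose ends are within horizontal distance $\xi$ of the ends of the arc.

\emph{Lengths.} For an edge on an upper or lower arc $(a,b)$ of a regular block, set
\[
    \len(e)=\wid(e)\,(1+\sigma\beta_e^2),\qquad \beta_e=a+b,
\]
where $\sigma>0$ is small. For the main edge of the exceptional arc $(d,1)$, set $\len(e)=\wid(e)+2d$. For all other edges, set $\len(e)=\wid(e)$. In particular, $\len(e)\geq\wid(e)$ always holds. A route of minimum cost is a path, and we call a path \emph{increasing} if $x$ increases along it.

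\emph{Regular blocks.} Let $p<q$. For $\sigma=0$, every route from $b_p$ to $b_q$ costs at least $b_q-b_p$, with equality exactly for the increasing routes of type $j$. Only finitely many walks have cost below any given bound. So for small $\sigma>0$, the cheapest routes are still increasing and of type $j$.

Such a route stays in one half, and by symmetry we consider the lower one. The only lower arc of type $j$ that reaches $b_q$ from the left is $(v_q,b_q)$, and no other such arc meets its interior. Hence the route consists of an increasing path $P$ from $b_p$ to $v_q$ followed by this arc. Along each lower edge $e$ of type $j$, the function $x^2-y/j$ is affine in $x$ with slope $\beta_e$. Therefore
\[
    \sum_{e\in P}\wid(e)=v_q-b_p
    \quad\text{and}\quad
    \sum_{e\in P}\wid(e)\beta_e=v_q^2-b_p^2.
\]
By strict convexity, $\sum_{e\in P}\wid(e)\beta_e^2$ is smallest exactly when all $\beta_e$ equal $b_p+v_q$, that is, when $P$ is the arc $(b_p,v_q)$. So there are exactly two cheapest routes, formed by the arcs $(b_p,v_q)$ and $(v_q,b_q)$ in the two halves. Let $P^-$ be the lower route and $P^+$ the upper one. Any edge of the upper arc $(b_p,v_q)$ satisfies (3).

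\emph{The exceptional block.} For each pair, let $P^+$ be the direct arc and $P^-$ the two arcs through the terminal $0$. Conditions (2) and (3) are clear. For the pairs $\{-1,d\}$ and $\{-1,1\}$, these are the only increasing routes of type $2$. They cost the horizontal distance between their ends, and every other route costs more.

For the pair $\{d,1\}$, both routes cost $1+d$. Let $P$ be any other route from $d$ to $1$ that is a path. We show that it costs more than $1+d$.
\begin{itemize}
\item Suppose $P$ contains the main edge of $(d,1)$. Then it costs at least $(1-d)+2d$. Equality would make $P$ increasing and of type $2$, so $P=P^+$.
\item Suppose $P$ reaches a point with $x\leq0$. Then it costs at least $d+1$. Equality would force $P$ to have type $2$ and to avoid $x<0$, so $P=P^-$.
\item Suppose $P$ stays in $x>0$ and contains the main edge of $(0,1)$. The left end $z$ of this edge lies below the axis and has $x\leq\xi$. Follow $P$ from $z$, away from the main edge, to the first terminal. This subpath runs below the axis and ends at $x\geq\rho$, so it passes over $[\xi,\rho]$ on edges of other types. Hence $P$ costs at least
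\[
    (d-\xi)+(1-\xi)+\eta(\rho-\xi)>1+d.
\]
\item In the remaining case, $P$ contains no edge of type $2$ over $[\frac14,\frac34]$. It then costs at least $1-d+\eta/2>1+d$.
\end{itemize}
This proves (1) for all pairs.
\end{proof}

\begin{figure}[ht]
\begin{center}
\begin{tikzpicture}[xscale=1.3]
\foreach \a/\b in {0/1,0/3,0/5,2/3,2/5,4/5,1/2,3/4,5/6} {
    \draw plot[domain=\a:\b,samples=40,smooth] (\x,{-0.25*(\x-\a)*(\b-\x)});
    \draw plot[domain=\a:\b,samples=60,smooth] (\x,{0.25*(\x-\a)*(\b-\x)+0.5*sin(90*\x)*sin(90*\x)});
}
\foreach \p/\n in {0/b_1,1/v_2,2/b_2,3/v_3,4/b_3,5/v_4,6/b_4} {
    \node at (\p,-1.95) {$\n$};
}
\foreach \p in {0,2,4,6} {\node[draw,circle,fill=black,inner sep=1.6pt] at (\p,0) {};}
\foreach \p in {1,3,5} {\node[draw,circle,fill=white,inner sep=1.6pt] at (\p,0) {};}
\end{tikzpicture}
\end{center}
\caption{A sketch of the arcs of a regular block with four terminals (black). The lower routes pass through terminals of earlier blocks (white), while the upper routes miss them.}
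\label{fig:network}
\end{figure}

\begin{example}
For $\Lambda=(0,1,1)$, the arcs of type $2$ form a cycle through the three terminals. For $\Lambda=(0,1,1,1)$, they form $K_4$. These are the familiar graphs with a double and a triple second eigenvalue. Arcs of one regular block start to cross when it has four terminals, and convexity is what prevents the crossings from creating shortcuts.
\end{example}

\section{Discrete Schr\"odinger operator}
\label{sec:discrete}

We now replace each edge of the network by a long path. The rate of decay along the path depends on the spectral parameter, and this produces the $j$-costs.

\begin{theorem}
\label{thm:discrete}
Every admissible sequence is stably realized on some connected planar graph.
\end{theorem}
\begin{proof}
After a shift, we may assume $\theta_1=0$.

\emph{Decay rates.} Let $h(\lambda)=(\theta_r+1)^2+3-(\lambda+1)^2$, so that $h(\theta_j)\geq3$ for all $j$. Put
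\[
    \tau_i=\frac{1}{2\theta_i+2},\qquad \omega_i=\theta_i+\tau_ih(\theta_i).
\]
Since $h'(\theta_i)=-1/\tau_i$, we have
\[
    \frac{\omega_i-\theta_j}{\tau_i}=h(\theta_j)+(\theta_i-\theta_j)^2.
\]
Write this number as $2\cosh\alpha_{ij}$ with $\alpha_{ij}>0$. For fixed $j$, the rate $\alpha_{ij}$ is strictly smallest at $i=j$. Choose $\eta\in(0,1]$ such that $\alpha_{ij}\geq(1+\eta)\alpha_{jj}$ whenever $i\neq j$, and let $\Gamma$ be the network from Lemma~\ref{lem:network}.

\emph{The family.} Let $\cQ$ be the cube with one coordinate $s_a\in[-1,1]$ for each terminal $a$, and one coordinate $s_{ab}\in[-1,1]$ for each pair of distinct terminals in the same block. Fix $\kappa\in(0,\frac12]$ such that $3\kappa\leq\theta_{j+1}-\theta_j$ for all $j<r$. Let $\delta>0$ be small, and let $n$ be a large integer chosen after $\delta$.

Obtain $G$ by subdividing each edge $e$ of $\Gamma$ with $\lceil n\len(e)\rceil$ new vertices, except that the edges $e_{ab}$ receive $\lceil n(\len(e_{ab})-\delta)\rceil$ new vertices. We call the path formed by the new vertices of an edge a \emph{wire}. The graph $G$ is simple, connected, and planar. Define $A(s)\in\mdso(G)$ as follows.
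\begin{itemize}
\item The diagonal entry is $\lambda_a+\kappa s_a$ at a terminal $a$, and $\theta_r+1$ at every other vertex of $\Gamma$.
\item On a wire of type $i$, the diagonal entries are $\omega_i$ and the entries on the edges are $-\tau_i$.
\item The two edges that attach a wire to $V(\Gamma)$ have entry $-1/n$. For the wire of $e_{ab}$, where $a,b\in C_i$, one of these two entries is multiplied by $\exp(-n\alpha_{ii}\delta(1+s_{ab}))$.
\end{itemize}

\emph{Eliminating the wires.} Fix $j$. All estimates below are uniform in $s$. On a wire of type $i$ with $p$ vertices, $A(s)-\theta_jI$ is the tridiagonal matrix with diagonal entries $2\tau_i\cosh\alpha_{ij}$ and neighboring entries $-\tau_i$. It is positive definite, and its inverse has norm at most $1/\tau_i$. The entry of the inverse between the two ends is
\[
    \frac{\sinh\alpha_{ij}}{\tau_i\sinh((p+1)\alpha_{ij})}.
\]
Hence the Schur complement of all the wires is a matrix $D-T$ indexed by $V(\Gamma)$, where $D$ is diagonal with
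\[
    D_{vv}=A(s)_{vv}-\theta_j+O(n^{-2}),
\]
and $T_{uv}$ is the sum of positive numbers
\[
    t_e=\exp(-n\alpha_{jj}c_e+o(n))
\]
over the edges $e$ of $\Gamma$ between $u$ and $v$. For an edge of type $j$, we have $c_e=\len(e)+\delta s_{ab}$ if $e=e_{ab}$, and $c_e=\len(e)$ otherwise. For every edge, $c_e$ is at least $1-O(\delta)$ times the $j$-cost of $e$.

Let $U=V(\Gamma)\setminus C_j$. For large $n$, the entries $D_{vv}$ with $v\in U$ are bounded and have absolute value at least $\kappa$. They are negative exactly at the $k_j-1$ terminals of the earlier blocks. Since $T$ is exponentially small, $(D-T)[U]$ is invertible with $k_j-1$ negative eigenvalues. Consequently,
\begin{equation}
\label{eq:inertia}
    \text{$(A(s)-\theta_jI)[V(G)\setminus C_j]$ is invertible and has $n_-=k_j-1$.}
\end{equation}
Let $S_j(s)$ be its Schur complement, an $m_j\times m_j$ matrix.

\emph{Signs on the faces.} For $a\in C_j$ we have $S_j(s)_{aa}=\kappa s_a+o(1)$. For distinct $a,b\in C_j$, the Neumann series of $(D-T)[U]^{-1}$ gives
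\begin{equation}
\label{eq:walks}
    S_j(s)_{ab}=-\sum_{P}\frac{\prod_{e\in P}t_e}{\prod_{v\text{ interior to }P}D_{vv}},
\end{equation}
where $P$ runs over the routes between $a$ and $b$, and edges and vertices are counted with multiplicity. Each term has absolute value $\exp(-n\alpha_{jj}c(P)+o(n))$, where $c(P)=\sum_{e\in P}c_e$.

Let $c_0$ be the minimum cost of a route between $a$ and $b$. By Lemma~\ref{lem:network}(1) and (3),
\[
    c(P^+_{ab})=c_0+\delta s_{ab}\quad\text{and}\quad c(P^-_{ab})=c_0.
\]
The costs of all other routes exceed $c_0$ by a fixed positive amount. So if $\delta$ is small, then $c(P)>c_0+2\delta$ for these routes. There are at most $|E(\Gamma)|^p$ routes with $p$ edges, and each $t_e$ is exponentially small. Hence all other routes together contribute at most $\exp(-n\alpha_{jj}(c_0+2\delta)+o(n))$ in absolute value.

Thus $P^+_{ab}$ dominates \eqref{eq:walks} on the face $s_{ab}=-1$, while $P^-_{ab}$ dominates it on the face $s_{ab}=1$. By Lemma~\ref{lem:network}(2), the denominator is positive for $P^+_{ab}$ and negative for $P^-_{ab}$. For large $n$ we conclude that
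\begin{equation}
\label{eq:faces}
    \pm S_j(s)_{aa}>0\ \text{ if } s_a=\pm1,
    \qquad
    \pm S_j(s)_{ab}>0\ \text{ if } s_{ab}=\pm1.
\end{equation}

\emph{Stability.} Fix $\delta$ and $n$ so that \eqref{eq:inertia} and \eqref{eq:faces} hold for all $j$. These conditions are open and $\cQ$ is compact. So they remain true when each $A(s)-\theta_jI$ is replaced by a continuous $B_j(s)$ that is uniformly close enough to it. The entries on and above the diagonals of the $r$ Schur complements correspond one to one to the coordinates of $\cQ$. By Lemma~\ref{lem:miranda}, all these Schur complements vanish at one point $s$. At this point, $n_-(B_j(s))=k_j-1$ and $n_0(B_j(s))=m_j$ for all $j$.
\end{proof}

\section{Membrane and potential}
\label{sec:continuum}

In this section, $A(s)$ is any family that stably realizes $\Lambda$ on a connected planar graph $G=(V,E)$. We approximate it by differential operators. The general strategy is that of \cite{CdV87}, and the constructions are the classical rooms and passages and the crushed ice of \cite{RT75}. We give the estimates because we need them uniformly in $s$.

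Let $\mu=\mu(s)$ be the smallest eigenvalue of $A(s)$, and let $\phi=\phi(s)$ be its positive unit eigenvector. Both are smooth in $s$ by the Perron--Frobenius theorem. Put $\Phi=\operatorname{diag}(\phi)$ and $L=\Phi(A-\mu I)\Phi$. Then $L$ is a weighted Laplacian matrix:
\[
    x\trans Lx=\sum_{e=\{u,v\}\in E}a_e(x_u-x_v)^2,
    \qquad a_e=-\phi_uA_{uv}\phi_v>0.
\]

\begin{lemma}
\label{lem:transfer}
For each small $\eps>0$ and each $s\in\cQ$, let $H$ be a nonnegative self-adjoint operator with compact resolvent on a real Hilbert space with squared norm $\cM$. Let $\cE$ be its quadratic form, and let $\ell$ be a bounded surjective linear map from the form domain to $\R^V$. Assume that for fixed $\eps$ the form domains can be identified so that $\cE$, $\cM$, and $\ell$ are continuous in $s$. Suppose that, uniformly in $s$ as $\eps\to0$,
\begin{enumerate}[label={\rm(\alph*)}]
\item $\bigl|\cM(f)-|\Phi\ell f|^2\bigr|\leq o(1)\,(\cE(f)+|\ell f|^2)$, and
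\item $\inf\{\cE(f):\ell f=x\}=x\trans Lx+o(1)|x|^2$.
\end{enumerate}
Put $q_j=\cE+(\mu-\theta_j)\cM$. Then the matrices $B_j(s)=\Phi^{-1}(q_j/\ell)\Phi^{-1}$ are defined for small $\eps$, are continuous in $s$, and converge uniformly to $A(s)-\theta_jI$. In particular, for every small $\eps$ there is an $s$ for which the spectrum of $H+\mu(s)$ begins with $\Lambda$.
\end{lemma}
\begin{proof}
By (a),
\[
    \bigl|q_j(f)-\cE(f)-(\mu-\theta_j)|\Phi\ell f|^2\bigr|\leq o(1)\,(\cE(f)+|\ell f|^2).
\]
On $\ker\ell$ we have $q_j\geq\frac12\cE\geq\frac14(\cE+\cM)$, so Lemma~\ref{lem:quotient} applies. Minimizing over $\ell f=x$ and using (b), we get
\[
    q_j/\ell\to L+(\mu-\theta_j)\Phi^2=\Phi(A-\theta_jI)\Phi.
\]
Now Definition~\ref{def:stable} and Lemma~\ref{lem:quotient} give an $s$ such that, for every $j$, the operator $H+\mu(s)$ has exactly $k_j-1$ eigenvalues below $\theta_j$ and has $\theta_j$ with multiplicity $m_j$.
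\end{proof}

We begin with the Neumann problem.

\begin{theorem}
\label{thm:neumann}
There is a domain whose Neumann spectrum begins with $(\lambda_i-\lambda_1)_{i=1}^N$.
\end{theorem}
\begin{proof}
Draw $G$ with straight edges and vertices $p_v$. Let $D_v$ be the disc with center $p_v$ and area $\phi_v^2$. Enlarge the drawing so that, for all $s$, the closed discs are disjoint, each edge meets only the discs at its ends, and the midpoints of the edges lie outside the closed discs. Let $d_e$ be the length of the part of $e$ outside the discs. Let $R_e$ be the rectangle centered on this part with width $w_e=\eps a_ed_e$ and length $d_e+2w_e$. For small $\eps$, the rectangles are disjoint and their short sides lie in the discs.

Cut the union of the discs and rectangles across the midpoints of the edges. The resulting cell around $p_v$ is star-shaped with respect to $p_v$. Round off the corners between discs and rectangles by adding regions of diameter at most $\eps$, smoothly in $s$, so that the cells $U_v$ stay star-shaped. This gives a smooth family of domains $\Omega=\Omega_\eps(s)$. Put
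\[
    \cE(f)=\frac1\eps\int_\Omega|\nabla f|^2,\qquad \cM(f)=\int_\Omega f^2,
\]
and let $\ell_v f$ be the mean of $f$ over a fixed small disc around $p_v$. Constants below are independent of $\eps$ and $s$.

Each $U_v$ is star-shaped and lies between two fixed discs centered at $p_v$. Integration along rays, together with the Poincar\'e inequality on the smaller disc, gives
\[
    \int_{U_v}(f-\ell_vf)^2\leq C\int_{U_v}|\nabla f|^2\leq C\eps\,\cE(f).
\]
Since $U_v$ has area $\phi_v^2+O(\eps)$, condition (a) of Lemma~\ref{lem:transfer} follows.

For (b), let $\ell f=x$. Let $I\subset D_u$ and $I'\subset D_v$ be the short sides of $R_e$, and let $f_I$ and $f_{I'}$ be the means of $f$ on them. The Cauchy--Schwarz inequality gives
\[
    \frac1\eps\int_{R_e}|\nabla f|^2\geq\frac{a_ed_e}{d_e+2w_e}(f_I-f_{I'})^2.
\]
The trace from $H^1(D_u)$ to $L^4$ of a chord is bounded, uniformly over the chords. Hence
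\[
    |f_I-x_u|\leq w_e^{-1/4}\|f-x_u\|_{L^4(I)}\leq C\eps^{-1/4}\|\nabla f\|_{L^2(D_u)}\leq C\eps^{1/4}\cE(f)^{1/2},
\]
and likewise for $I'$. Summing over $e$, we obtain $\cE(f)\geq x\trans Lx-o(1)(\cE(f)+|x|^2)$, which gives the lower bound in (b). For the upper bound, let $f_x$ equal $x_v$ within distance $C\eps$ of $D_v$, and interpolate linearly along the rest of each rectangle. Then $\ell f_x=x$ and $\cE(f_x)=(1+O(\eps))\,x\trans Lx$.

The operator $H$ is unitarily equivalent to the Neumann Laplacian of $\sqrt\eps\,\Omega$. By Lemma~\ref{lem:transfer}, the spectrum of $H+\mu(s)$ begins with $\Lambda$ for some $\eps$ and $s$. The smallest eigenvalue of $H$ is $0$, so $\mu(s)=\lambda_1$.
\end{proof}

The same domains can be imitated by a potential, with no change in the metric.

\begin{theorem}
\label{thm:potential}
Let $(\Sigma,g)$ be any compact connected Riemannian surface, with the Dirichlet condition if it has a boundary. There is a smooth real function $W$ on $\Sigma$ such that the spectrum of $-\Delta_g+W$ begins with $\Lambda$.
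\end{theorem}
\begin{proof}
Take a conformal coordinate $z$ centered at an interior point, with $g=|dz|^2$ at that point. Use the coordinate $z/\sqrt\eps$ to regard $\Omega=\Omega_\eps(s)$ as a subset of $\Sigma$. On any fixed disc in this coordinate, the metric $g/\eps$ is conformal to the Euclidean metric with factor $1+o(1)$.

Choose smooth functions $\chi,\chi':\Sigma\to[0,1]$, depending smoothly on $s$, that agree with the indicator function of $\Omega$ outside the $\eps^2$-neighborhood of $\partial\Omega$, such that $\chi=1$ on $\Omega$ and $\chi'=0$ outside $\Omega$. This neighborhood has area $O(\eps^2)$. Put $\gamma=\chi+\eps^3$. Using the metric $g/\eps$, define
\[
    \cE(f)=\frac1\eps\int_\Sigma\gamma\bigl(|\nabla f|^2+(1-\chi')f^2\bigr),
    \qquad
    \cM(f)=\int_\Sigma\gamma f^2,
\]
and keep the map $\ell$ from the previous proof.

The new form $\cE$ is at least the old one, and $\int_{\Sigma\setminus\Omega}\gamma f^2\leq\eps\,\cE(f)$. Hence (a) and the lower bound in (b) still hold. The edges leave each disc at fixed distinct angles, so the test function $f_x$ has Lipschitz constant $O(|x|)$ for the Euclidean distance. Extend it, with a Lipschitz constant of the same order, to a function supported in a fixed disc. The neighborhood of $\partial\Omega$ then adds $O(\eps)|x|^2$ to its energy, and the term $\eps^3$ in $\gamma$ adds $O(\eps^2)|x|^2$. This gives the upper bound in (b).

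Multiplication by $\sqrt\gamma$ shows that $H+\mu(s)$ is unitarily equivalent to $-\Delta_g+W_s$, where
\[
    W_s=\frac{\Delta_g\sqrt\gamma}{\sqrt\gamma}+\frac{1-\chi'}{\eps}+\mu(s).
\]
The theorem follows from Lemma~\ref{lem:transfer}.
\end{proof}

A positive potential can in turn be imitated by small holes. We use the following case of a theorem of Dal Maso and Malusa. Let $\mathbb{D}$ be the unit disc and $W$ a positive continuous function on its closure. In each square $Q$ of the grid of mesh $h=1/n$ that is compactly contained in $\mathbb{D}$, remove the concentric closed disc whose radius $r_Q$ satisfies
\[
    \frac{2\pi}{\log(h/(2r_Q))}=\int_QW.
\]
Let $\mathbb{D}_h(W)$ be the remaining domain. Let $R_h(W)$ be the inverse of its Dirichlet Laplacian, extended by zero to an operator on $L^2(\mathbb{D})$, and let $R(W)$ be the inverse of $-\Delta+W$ on $\mathbb{D}$ with the Dirichlet condition.

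\begin{theorem}[Dal Maso and Malusa \cite{DM95}]
\label{thm:ice}
For every $f\in L^2(\mathbb{D})$, the functions $R_h(W)f$ converge to $R(W)f$ weakly in $H^1_0(\mathbb{D})$ as $h\to0$.
\end{theorem}

\begin{theorem}
\label{thm:dirichlet}
For every sufficiently large $C$, there is a domain whose Dirichlet spectrum begins with $(\lambda_i+C)_{i=1}^N$.
\end{theorem}
\begin{proof}
Apply the proof of Theorem~\ref{thm:potential} to the closed unit disc. Fix $\eps$ so small that the matrices $B_j(s)$ of Lemma~\ref{lem:transfer} are within $\eps_0/2$ of $A(s)-\theta_jI$. After the unitary equivalence, $q_j$ is the form of $-\Delta+W_s-\theta_j$, and $\ell$ is a bounded map on $L^2(\mathbb{D})$. Let $C$ be such that $W_s+C\geq1$ for all $s$.

We claim that $R_h(W_s+C)\to R(W_s+C)$ in operator norm, uniformly in $s$. The operators $R_h(W)$ are self-adjoint and uniformly bounded from $L^2$ to $H^1_0$, which embeds compactly in $L^2$. So Theorem~\ref{thm:ice} implies convergence in norm for each fixed $W$. The holes grow with $W$, and hence
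\[
    R_h(W+\delta)\leq R_h(W')\leq R_h(W-\delta)
    \quad\text{whenever } |W'-W|\leq\delta<\min W.
\]
Since $R(W)$ is continuous in $W$ and $\cQ$ is compact, the claim follows. For fixed $h$, the radii of the holes are continuous in $s$, so $R_h(W_s+C)$ is norm continuous in $s$.

For a nonnegative compact operator $R$ on $L^2(\mathbb{D})$, consider
\[
    \tilde q_j(y)=\|y\|^2-(\theta_j+C)\langle Ry,y\rangle,
    \qquad \tilde\ell y=\ell(R^{1/2}y).
\]
These depend continuously on $R$ in norm. For $R=R(W_s+C)$, the substitution $f=R^{1/2}y$ shows that they satisfy the hypotheses of Lemma~\ref{lem:quotient} and that $\tilde q_j/\tilde\ell=q_j/\ell$. For $R=R_h(W_s+C)$ with $h$ small, the matrices $\Phi^{-1}(\tilde q_j/\tilde\ell)\Phi^{-1}$ are therefore defined, continuous in $s$, and within $\eps_0$ of $A(s)-\theta_jI$. In this case, $n_-(\tilde q_j)$ and $n_0(\tilde q_j)$ count the Dirichlet eigenvalues of $\mathbb{D}_h(W_s+C)$ that are below and equal to $\theta_j+C$, respectively. Definition~\ref{def:stable} provides the required $s$.
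\end{proof}

We can now state the complete solution.

\begin{theorem}
\label{thm:main}
For a finite nondecreasing sequence $\Lambda=(\lambda_1,\ldots,\lambda_N)$, the following are equivalent.
\begin{enumerate}[label={\rm(\arabic*)}]
\item $\Lambda$ is admissible, that is, it satisfies \eqref{eq:adm}.
\item $\Lambda$ is stably realized on a connected planar graph.
\item $\Lambda$ begins the spectrum of $-\Delta+W$ on the round two-sphere for some smooth real $W$.
\item $(\lambda_i-\lambda_1)_{i=1}^N$ begins the Neumann spectrum of a domain.
\item $(\lambda_i+C)_{i=1}^N$ begins the Dirichlet spectrum of a domain for some constant $C$.
\end{enumerate}
\end{theorem}
\begin{proof}
Theorem~\ref{thm:discrete} shows that (1) implies (2). By Theorems~\ref{thm:potential}, \ref{thm:neumann}, and \ref{thm:dirichlet}, statement (2) implies (3), (4), and (5). Each of the last three implies (1) by Theorem~\ref{thm:upper}.
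\end{proof}

\begin{remark}
In all our constructions, the next eigenvalue is strictly larger than the last prescribed one. The constant in (5) cannot be dropped, since Dirichlet eigenvalues in the plane satisfy $\lambda_2\leq3\lambda_1$ \cite{PPW56}. Thus (5) says that the gaps between the first Dirichlet eigenvalues can be prescribed subject only to \eqref{eq:adm}.
\end{remark}

\begin{example}
\label{ex:max}
For every $r\geq2$, there is a domain whose first $r$ distinct Neumann eigenvalues are $0,1,\ldots,r-1$, with multiplicities given by the first $r$ terms of
\[
    1,\ 3,\ 5,\ 10,\ 20,\ 40,\ \ldots.
\]
Each of these eigenvalues has the largest multiplicity that its position allows.
\end{example}

\begin{corollary}
Let $N\geq2$. In each of the settings {\rm(3)--(5)}, the minimum number of distinct values among the first $N$ eigenvalues is $2+\lceil\log_2((N+1)/5)\rceil$.
\end{corollary}
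\begin{proof}
By induction, the $j$-th block of an admissible sequence ends at an index at most $5\cdot2^{j-2}-1$ for $j\geq2$. The multiplicities in Example~\ref{ex:max} attain this bound for every $j$.
\end{proof}

\section{Concluding remarks}
\label{sec:conclusion}

We have shown that the multiplicity bounds in the plane and on the sphere act independently at different eigenvalues, and that they are the only obstruction to prescribing a finite part of the spectrum, up to a shift. The construction also gives a reading of the condition $m_j\leq k_j$: the $k_j-1$ smaller eigenvalues cut a line into $k_j$ intervals, and each interval has room for one copy of $\theta_j$.

Several questions remain. On the sphere we use a potential, and our method does not decide which admissible sequences begin the spectrum of a Riemannian metric without one. Our domains may have many holes, so the inverse problem with a bounded number of holes is not addressed here. On surfaces of positive genus, Theorems~\ref{thm:discrete} and \ref{thm:potential} show that \eqref{eq:adm} is sufficient, but it is not necessary. Finally, we do not know the order of the smallest planar graph that stably realizes a given admissible sequence.

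\end{document}
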